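\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\<{\langle}
\def\>{\rangle}
\def\p{\partial}
\def\Ric{{\rm Ric}}
\def\dv{{\rm div}}
\def\ep{\epsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\step}[1]{\par\vspace{0.15in}\noindent $\bullet$ {\bf #1}%
\par\nopagebreak\vspace{0.1in}}

\begin{document}

\title{Type I Scalar Curvature Bound for Finite Time Singularities
of Pluriclosed Flow on K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the generalized scalar curvature is of Type I at every
finite time singularity of the pluriclosed flow on a compact K\"ahler
manifold, for arbitrary pluriclosed initial metrics. The rate is sharp.
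Volume non-collapsing follows, as does Perelman's diameter estimate
in the Fano case.
\end{abstract}

\section{Introduction}

Let $M$ be a compact connected complex manifold of complex dimension $n$
which admits K\"ahler metrics. We study the pluriclosed flow of J. Streets
and G. Tian \cite{st1,st2},
\begin{equation}\label{pcf}
\frac{\p\omega}{\p t}=-2\rho^{1,1},\qquad \omega(0)=\omega_0,
\end{equation}
where $\rho$ is the Ricci form of the Bismut connection of $\omega$, and
$\omega_0$ is any Hermitian metric with $\p\bar\p\omega_0=0$. There is a
unique solution on a maximal interval $[0,T)$. It is the K\"ahler-Ricci flow
when $d\omega_0=0$. Our concern is how fast the scalar curvature can grow
when $T<\infty$.

Write $H$ for the torsion of the Bismut connection, $\theta$ for the Lee
form, and $R$, $\Delta$ for the Riemannian scalar curvature and Laplacian.
When there is torsion, the role of $R$ is taken over by the {\it generalized
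scalar curvature}
$$R^{H,\phi}=R-\tfrac1{12}|H|^2+2\Delta\phi-|\nabla\phi|^2,$$
where the dilaton $\phi$ solves
\begin{equation}\label{dilaton}
\Box\phi=\tfrac16|H|^2,\quad \phi(\cdot,0)=0,\qquad
\Box:=\p_t-\Delta+\<\theta,\nabla\,\cdot\,\>.
\end{equation}
Streets \cite{s-scalar} showed that it obeys the exact analogue of
Hamilton's equation $\Box R=2|\Ric|^2$, so it is bounded from below. For
K\"ahler initial data $\phi=0$ and $R^{H,\phi}=R$. Our main result is the
upper bound.

\begin{theorem}\label{th:typeI}
If $T<\infty$, there is a constant $C$ such that on $M\times[0,T)$ we have
$0\le\phi\le C$ and
$$-C\le R^{H,\phi}\le R^{H,\phi}+|\theta-d\phi|^2\le\frac{C}{T-t}.$$
\end{theorem}

No symmetry, projectivity or smallness of the torsion is assumed, and the
volume may or may not tend to zero.

\begin{remark}
For the K\"ahler-Ricci flow, this bound is due to G. Perelman when
$[\omega_0]$ is proportional to $c_1(M)$, see \cite{sesum-tian}. Z. Zhang
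\cite{zhang} proved that $R$ is unbounded at any finite singular time, and that
$R\le C(T-t)^{-2}$ when the limiting class is semi-ample. The general Type I
bound was conjectured by W. Jian, J. Song and Tian \cite{jst} and has recently
been proved by Jian and Song \cite{js1}. Their theorem is the case $H=0$ of
Theorem \ref{th:typeI}.

For non-K\"ahler initial metrics, the flow on K\"ahler manifolds is studied in
the recent paper of Streets \cite{s-kahler}, which exploits the lower bound for
$R^{H,\phi}$ and proves, in particular, convergence when $c_1(M)=0$. Toric
generalized K\"ahler structures on Fano manifolds are treated in
\cite{asu,huang-zhu}. To our knowledge, the Type I problem for general
pluriclosed metrics was open, even on Fano manifolds.
\end{remark}

The second theorem shows that the rate is attained at every singularity, and
gives geometric consequences.

\begin{theorem}\label{th:geometry}
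Suppose $T<\infty$.
\begin{enumerate}
\item[(1)] $\limsup_{t\to T}\,(T-t)\max_M\big(R^{H,\phi}+|\theta-d\phi|^2\big)>0$.
\item[(2)] There is $c>0$ such that ${\rm Vol}_t\,B_t(x,r)\ge cr^{2n}$ for all
$x\in M$, $t\in[0,T)$ and $0<r\le\sqrt{T-t}$.
\end{enumerate}
Moreover, if $M$ is Fano and $\omega_0$ lies in the Aeppli class $2\pi c_1(M)$,
then $T=\frac12$ and ${\rm diam}(M,\omega(t))\le C\sqrt{T-t}$.
\end{theorem}

From \cite{js1} we take the plan of measuring a one-form modulo closed forms
against a conjugate heat kernel, and of iterating over the scales where the
entropy is almost constant; see also \cite{li-zhang}. Two of the ingredients
used there are missing for (\ref{pcf}). One is the bounded potential which,
as in \cite{zhang}, is fed into the parabolic Schwarz Lemma. We construct a
substitute from the identity (\ref{key}) below. The other is R. Bamler's
compactness and structure theory for Ricci flows. We replace it by an
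inequality on a single smooth time slice, Lemma \ref{poincare}. There is also
a new difficulty. The Ricci form $\rho$ and closed $(1,1)$-forms evolve by
two different heat equations, with opposite signs of the torsion, and the
entropy does not directly control $\rho$. We use the two equations together.

\section{Proof of Theorem \ref{th:typeI}}

Put $\tau=T-t$ and $\omega=g(J\cdot,\cdot)$. Vectors and one-forms are
identified by $g$, so $J\alpha=-\alpha\circ J$, and $d^c=Jd$ on functions.
Inner products are those of tensors, summed over all indices in an orthonormal
frame $\{e_i\}$. We set $\Lambda F=\frac12F(e_i,Je_i,\dots)$, so that
$\Lambda F=\frac12\<F,\omega\>$ for two-forms. The Levi-Civita connection is
$\nabla$, and $\nabla^\pm=\nabla\pm\frac12H$. Thus $\nabla^+$ is the Bismut
connection, and $H$ has type $(2,1)+(1,2)$. Positive constants $C$, $c$ depend
only on the given flow and may change from line to line.

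We use the following standard facts, see \cite{ai,gfs,st1,st2}. Every
Hermitian metric satisfies
\begin{equation}\label{herm}
\theta=\Lambda d\omega,\quad \Lambda d\theta=0,\quad
\Lambda dJ\alpha=-d^*\alpha-\<\theta,\alpha\>,\quad \rho=\rho_C+dJ\theta,
\end{equation}
where $\rho_C=-\frac12dd^c\log\omega^n$ is the Chern-Ricci form. In particular
$\Box=\p_t-\Lambda dd^c$. A pluriclosed metric also satisfies
\begin{equation}\label{lee}
d^*\theta+|\theta|^2=\tfrac16|H|^2 .
\end{equation}
Along (\ref{pcf}), with $H^2_{ij}=H_{ipq}H_{jpq}$,
\begin{equation}\label{grf}
(\p_t+\mathcal L_\theta)g=-2\Ric+\tfrac12H^2,\qquad
(\p_t+\mathcal L_\theta)H=-dd^*H .
\end{equation}
So, after pulling back by the flow of $\theta$, we have a generalized Ricci flow
whose heat operator is $\Box$. In holomorphic coordinates (\ref{pcf}) reads
\begin{equation}\label{hcf}
\p_tg_{j\bar k}=-2\Ric^{(2)}_{j\bar k}+2Q_{j\bar k},\qquad Q\ge0,
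\end{equation}
where $\Ric^{(2)}$ is the second Chern-Ricci tensor.

The proof has seven steps.

\step{Torsion Bound and the Limiting Class}

By the $\p\bar\p$-lemma, $\p\omega_0=\p\bar\p\alpha$ for a $(1,0)$-form $\alpha$.
Following \cite{efv}, extend $\omega$ to the closed form
$$\Omega=\Omega_t:=\omega_0+\p\alpha+\bar\p\bar\alpha-2\int_0^t\rho\,dt'
=\omega+\beta+\bar\beta,$$
where $\beta$ has type $(2,0)$. Since $\Omega_0-d(\alpha+\bar\alpha)$ has type
$(1,1)$, the class $[\Omega_t]=[\Omega_0]-4\pi t\,c_1(M)$ lies in
$H^{1,1}(M,\mathbb R)$. It corresponds to the Aeppli class of $\omega$.

We recall the estimate for the torsion potential $\beta$ from \cite{s-born}.
Let $\nabla^C$ be the Chern connection and
$\Theta_{jl\bar k}=\p_jg_{l\bar k}-\p_lg_{j\bar k}$ its torsion. From $d\Omega=0$
we get $\nabla^C_{\bar k}\beta_{jl}=-\sqrt{-1}\,\Theta_{jl\bar k}$. The traced
Bianchi identity
$g^{k\bar m}\nabla^C_k\Theta_{jl\bar m}=-(\p\theta^{1,0})_{jl}$ then gives
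$$\p_t\beta=-2\rho^{2,0}=2\sqrt{-1}\,\p\theta^{1,0}
=2g^{k\bar m}\nabla^C_k\nabla^C_{\bar m}\beta .$$
In $\Box|\beta|^2$ the curvature terms cancel by (\ref{hcf}), and $Q$ has a
favorable sign. Hence $\Box|\beta|^2\le-2|(\nabla^C)^{0,1}\beta|^2\le-c|H|^2$.
The Maximum Principle, applied to $\phi$ and to $|\beta|^2+6c\,\phi$, gives
\begin{equation}\label{c0}
|\Omega|\le C,\qquad 0\le\phi\le C .
\end{equation}

Let $\kappa$ be a K\"ahler form, $a\ge0$, and $V\subset M$ an irreducible
analytic set of dimension $p>0$. As $(\beta\wedge\bar\beta)^j\ge0$, for $t<T$
we have $\int_V(\Omega_t+a\kappa)^p\ge\int_V\omega^p>0$. By the criterion of
J.-P. Demailly and M. P\u aun \cite[Theorem 4.2]{dp}, these inequalities
say that $[\Omega_t]$ is a K\"ahler class. So
$[\Omega_T]:=[\Omega_0]-4\pi Tc_1(M)$ is nef.

The base-point-free theorem of C. Hacon and L. Xie \cite[Theorem 1.4]{hx}, in
the form given in \cite[Theorem 2.1]{js1}, states the following. If the sum of
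$c_1(K_M)$ and a K\"ahler class is nef, then it is the pull-back of a K\"ahler
class under a holomorphic map $\Phi:M\to Y$ onto a compact normal K\"ahler
space. We may therefore fix
\begin{equation}\label{eta}
\eta=\Phi^*\omega_Y\in[\Omega_T],\qquad \lambda:=\Lambda\eta\ge0,
\end{equation}
where $\omega_Y$ is locally the restriction of a K\"ahler metric on an open set
of some $\mathbb C^N$. If $Y$ is a point, $\eta=0$.

\step{Two Heat Equations}

For a two-form $F$ put $(H\cdot F)_k=\frac12H_{kij}F_{ij}$ and
$$\dv_\pm F=-d^*F\pm H\cdot F-\iota_\theta F .$$
Note that $(\dv_+F)_k=\nabla^+_iF_{ik}-\theta_iF_{ik}$.

\begin{lemma}\label{identities}
Let $F=F'+F''$ be a real two-form, with $F'$ of type $(1,1)$ and $F''$ of type
$(2,0)+(0,2)$. Then $H\cdot\omega=-J\theta$, and
\begin{equation}\label{kid}
J\Lambda dF=d^c\Lambda F-\dv_+F'+\dv_-F''.
\end{equation}
If $F$ is closed and the metric is varied with $\dot\omega=F'$, then
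\begin{equation}\label{var}
2J\dot\theta=d^c\Lambda F-\dv_-F .
\end{equation}
\end{lemma}

\begin{proof}
$dF(X,Y,Z)$ is the cyclic sum of $(\nabla^+_XF)(Y,Z)+F(H(X,Y),Z)$. Contracting,
\begin{equation*}
\begin{split}
(\Lambda dF)(Z)={}&Z(\Lambda F)+(\nabla^+_{e_i}F)(Je_i,Z)+F(H\cdot\omega,Z)\\
&+F(e_p,e_i)H(e_p,Je_i,Z).
\end{split}
\end{equation*}
The last term vanishes for $F'$, because $F'(\cdot,J\cdot)$ is symmetric. For
$F''$ it equals $-2(H\cdot F'')(JZ)$, by the type of $H$. The case $F=\omega$
gives $H\cdot\omega=-J\theta$. Since $F'(JX,Z)=-F'(X,JZ)$ and
$F''(JX,Z)=F''(X,JZ)$, the general case becomes
$$(\Lambda dF)(Z)=Z(\Lambda F)-(\dv_+F')(JZ)+(\dv_-F'')(JZ),$$
which is (\ref{kid}). Next, $d\omega(X,Y,Z)$ is the cyclic sum of $-H(X,Y,JZ)$, so
$$\dot\theta=\Lambda dF'-\tfrac12F'_{ij}\,d\omega(e_i,e_j,\cdot)
=\Lambda dF'-J(H\cdot F').$$
By (\ref{kid}) for $F'$, this means $J\dot\theta=d^c\Lambda F-\dv_+F'+H\cdot F'$.
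By (\ref{kid}) for the closed form $F$, we have
$d^c\Lambda F=\dv_+F'-\dv_-F''$. Together these give (\ref{var}).
\end{proof}

Apply (\ref{var}) to $F=\Omega$, which rescales the metric and leaves $\theta$
fixed, and to $F=-2\rho$. As $\p_t\rho_C=dd^c\Lambda\rho$, we obtain
\begin{equation}\label{minus}
\dv_-\Omega=0,\qquad \p_tJ\theta=\dv_-\rho-d^c\Lambda\rho,\qquad
\p_t\rho=d\,\dv_-\rho .
\end{equation}
A closed real $(1,1)$-form $\chi$ satisfies $d^c\Lambda\chi=\dv_+\chi$, by
(\ref{kid}). If it evolves by $\p_t\chi=dd^c\Lambda\chi$, then
\begin{equation}\label{plus}
\p_t\chi=d\,\dv_+\chi,\qquad \Box\Lambda\chi=\<\rho,\chi\>.
\end{equation}

The corresponding parabolic operators on one-forms are
\begin{equation*}
\begin{split}
L_\pm w&=\p_tw-\dv_\pm dw+d\big(d^*w+\<\theta,w\>\big)\\
&=(\p_t+\mathcal L_\theta+dd^*+d^*d)w\mp H\cdot dw .
\end{split}
\end{equation*}
Since $\nabla^\pm w=\nabla w\mp\frac12\iota_wH$, the Weitzenb\"ock formula and
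(\ref{grf}) give (compare \cite{ks})
\begin{equation}\label{bochner}
\begin{split}
\Box|w|^2&=-2|\nabla w|^2-\tfrac12|\iota_wH|^2\pm2\<\iota_wH,\nabla w\>
+2\<L_\pm w,w\>\\
&=-2|\nabla^\pm w|^2+2\<L_\pm w,w\>.
\end{split}
\end{equation}
For any two-form $F$ we have $2\<\nabla^+a,F\>=\<da-\iota_aH,F\>$. Completing the
square in (\ref{bochner}) thus shows that
\begin{equation}\label{square}
L_+a=-2H\cdot F\quad\Longrightarrow\quad
\Box|a|^2=-2|\nabla^+a-F|^2+2\<F,F-da\>.
\end{equation}

Now define
$$A=J(\theta-d\phi),\quad \hat\rho=\rho-dA=\rho_C+dd^c\phi,\quad
\sigma=\Lambda\hat\rho,\quad B=\nabla^+A-\rho .$$
By (\ref{herm}), (\ref{lee}) and (\ref{dilaton}),
$\sigma=\Lambda\rho+\p_t\phi$. Hence
\begin{equation}\label{volume}
\p_t\log(e^{-2\phi}\omega^n)=-2\sigma,\qquad \p_t\hat\rho=dd^c\sigma,
\end{equation}
and (\ref{plus}) applies to $\hat\rho$. The trace of (\ref{grf}) is
$2\Lambda\rho=R-\frac14|H|^2-d^*\theta$. With (\ref{lee}), it yields
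\begin{equation}\label{sigma}
2\sigma=R^{H,\phi}+|A|^2 .
\end{equation}
By (\ref{minus}),
$\p_tA=\dv_-\rho-d^c\sigma=\dv_-\rho-\dv_+\hat\rho=\dv_+dA-2H\cdot\rho$.
Also $d^*A+\<\theta,A\>=\Lambda d\theta=0$. Therefore
\begin{equation}\label{A}
L_+A=-2H\cdot\rho .
\end{equation}
Combining (\ref{plus}), (\ref{square}), (\ref{sigma}) and (\ref{A}), we recover
the evolution equation of \cite{s-scalar} in the form
\begin{equation}\label{R}
\Box R^{H,\phi}=2|B|^2 .
\end{equation}
In particular $2\sigma\ge R^{H,\phi}\ge-C$.

\step{Entropy Estimates}

Given a base point $(x_0,t_0)$, let $s=t_0-t$, and let
$d\nu_s=(4\pi s)^{-n}e^{-f}dV$ be the conjugate heat kernel measure of $\Box$ at
time $t_0-s$, with $\nu_0=\delta_{x_0}$. Thus for smooth functions $v$,
\begin{equation}\label{dual}
\int v\,d\nu_{s_2}-\int v\,d\nu_{s_1}=\int_{s_2}^{s_1}\!\!\int\Box v\,d\nu_s\,ds,
\qquad 0\le s_2\le s_1\le t_0 .
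\end{equation}
Write $\|\cdot\|_{p,s}$ for the $L^p(\nu_s)$ norm at time $t_0-s$ and
$\|\cdot\|_s=\|\cdot\|_{2,s}$. The subscript is dropped in integrals over $s$.

Say that a tensor $S$ has {\it finite energy} if $\int_0^{t_0}\|S\|^2$ is bounded
uniformly over all base points in $M\times(0,T)$. We have
$$\Box e^{-\phi}=-e^{-\phi}\big(\tfrac16|H|^2+|\nabla\phi|^2\big),
\qquad |\theta|\le C|H| .$$
So (\ref{c0}) and (\ref{dual}) show that {\it $H$ and $A$ have finite energy}.

From now on $t_0\in[T/2,T)$ and $\tau_0=T-t_0\le t_0$. No constant will depend
on $(x_0,t_0)$. Set
\begin{gather*}
\mathcal F=\int\big(R-\tfrac1{12}|H|^2+|\nabla f|^2\big)d\nu_s,\qquad
\mathcal N=\int f\,d\nu_s-n,\\
\mathcal W=s\mathcal F+\mathcal N-n,\qquad
E=\Ric-\tfrac14H^2+\nabla^2f-\frac{g}{2s}.
\end{gather*}
The entropy formula of \cite[Section 3]{s-scalar} (see also \cite{xli}) gives
\begin{equation}\label{W}
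\frac{d\mathcal W}{ds}\le\tfrac16\|H\|_s^2-2s\|E\|_s^2,
\end{equation}
and direct differentiation gives
$\frac{d}{ds}(s\mathcal N)=\mathcal W-\frac s6\|H\|_s^2$.
Both $\mathcal W$ and $\mathcal N$ tend to $0$ as $s\to0$, by the short time
asymptotics of the heat kernel. Also $\mathcal W(t_0)\ge-C$, by the logarithmic
Sobolev inequality of the initial metric. Since $H$ has finite energy, it follows
that $|\mathcal W|\le C$, then that $|\mathcal N|\le C$ and $\mathcal F\le C/s$,
and that
\begin{equation}\label{budget}
\int_0^{t_0}\big(s\|E\|^2+\|H\|^2\big)\,ds\le C .
\end{equation}
Integration by parts gives
$\int R^{H,\phi}d\nu_s=\mathcal F-\|\nabla(f-\phi)\|_s^2$. So, using (\ref{R}),
\begin{equation}\label{average}
\int R^{H,\phi}d\nu_s\le\frac Cs,\qquad \int_s^{t_0}\|B\|^2\le\frac Cs .
\end{equation}

For $0<\delta\le1$, call a subinterval of $(0,t_0]$ {\it $\delta$-good} if its
contribution to (\ref{budget}) is at most $\delta$. Among intervals with disjoint
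interiors, at most $C/\delta$ fail to be $\delta$-good.

By (\ref{grf}), $g$ is a super Ricci flow up to diffeomorphisms. Hence the
logarithmic Sobolev inequality of H.-J. Hein and A. Naber \cite{hein-naber}
holds \cite[Theorem 1.5]{hasl-naber}: if $\|z\|_s=1$, then
$\int z^2\log z^2\,d\nu_s\le4s\|\nabla z\|^2_s$. Apply it to a multiple of
$v^{p/2}$, where $v>0$, $\Box v=0$ and $p-1$ is a constant multiple of $1/s$. It
shows that $\|v\|_{p,s}$ is nondecreasing in $s$. As in
\cite[Theorem 12.1]{bamler}, we get for all $v\ge0$ with $\Box v=0$,
\begin{equation}\label{hyper}
\|v\|_{q,s_2}\le\|v\|_{p,s_1}\qquad\text{if}\quad 1<p\le q,\quad
\frac{s_1}{s_2}\ge\frac{q-1}{p-1}.
\end{equation}

\step{Primitives of Exact Forms}

The good term in (\ref{bochner}) does not control $dw$. To repair this we use
the weight $\zeta=2+e^{-\phi}\in[2,3]$. Suppose that functions $q,P\ge0$ and $k$
satisfy $\Box q\le-2P+k$ and $|\nabla q|^2\le4qP$. Then
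$2|\<\nabla\zeta,\nabla q\>|\le e^{-\phi}(q|\nabla\phi|^2+4P)$, and so
\begin{equation}\label{weight}
\Box(\zeta q)\le-2P-\tfrac16e^{-\phi}|H|^2q+\zeta k .
\end{equation}
For a one-form $w$, put $\mathcal E_w(s)=\int\zeta|w|^2d\nu_s$.

\begin{lemma}\label{linear}
Let $S$ have finite energy and let $L_\pm w=S$ on $M\times[t_0-s_1,t_0]$. Let $v$
solve $\Box v=0$ with $v=|w|$ at time $t_0-s_1$. Then, with $C$ depending also on
$S$,
\begin{equation}\label{pointwise}
|w|\le v+C\sqrt{s_1},
\end{equation}
and for $0\le s_2\le s_1$ and $0<\ep\le1$,
\begin{equation}\label{energy}
\mathcal E_w(s_2)+c\int_{s_2}^{s_1}\Big(\|\nabla w\|^2+\big\||H|w\big\|^2\Big)
\le(1+\ep)\,\mathcal E_w(s_1)+\frac{Cs_1}{\ep}.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{bochner}), $\Box(|w|^2+\ep^2)^{1/2}\le|S|$. Apply (\ref{dual}) at an
arbitrary base point of $M\times[t_0-s_1,t_0]$, use Cauchy-Schwarz, and let
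$\ep\to0$. This gives (\ref{pointwise}). Next take $q=|w|^2$,
$P=|\nabla^\pm w|^2$ and $k=2|S||w|$ in (\ref{weight}). As $\phi$ is bounded,
$$\Box(\zeta|w|^2)+c\big(|\nabla w|^2+|H|^2|w|^2\big)\le6|S||w|
\le\frac{\ep}{2s_1}\zeta|w|^2+\frac{Cs_1}{\ep}|S|^2 .$$
Now (\ref{dual}) and Gronwall's inequality give (\ref{energy}), because
$e^{\ep/2}\le1+\ep$.
\end{proof}

The next lemma takes the place of the vanishing argument on limiting solitons in
\cite{js1}. The point is to test the Weitzenb\"ock formula against a bounded
form, so that only the $L^2$ norm of $E$ appears.

\begin{lemma}\label{poincare}
If a one-form $w$ at time $t_0-s$ satisfies $d^*w+\<\nabla f,w\>=0$, then
$$\|w\|_{1,s}\le\sqrt{2s}\,\|dw\|_s+2s\,\|E\|_s\|w\|_s .$$
\end{lemma}

\begin{proof}
For every one-form $\psi$, the weighted Weitzenb\"ock formula gives
$$\int(\Ric+\nabla^2f)(w,\psi)\,d\nu_s=\int\<dw-\nabla w,\nabla\psi\>\,d\nu_s .$$
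Take $\psi=w/m$ with $m=(|w|^2+\ep^2)^{1/2}$ and $\ep>0$. Then
$\nabla_i\psi=\Pi\nabla_iw$, where $\Pi=m^{-1}({\rm Id}-m^{-2}w\otimes w)$ is
symmetric and $0\le\Pi\le1/\ep$. Since
$\<X-Y,\Pi Y\>\le\frac14\<X,\Pi X\>$, the right side is at most
$\|dw\|_s^2/(4\ep)$. On the left, $\Ric+\nabla^2f\ge E+g/(2s)$ and
$|w|-\ep\le|w|^2/m\le|w|$. Hence
$$\|w\|_{1,s}\le\ep+\frac{s}{2\ep}\|dw\|^2_s+2s\int|E||w|\,d\nu_s ,$$
and we minimize over $\ep$.
\end{proof}

Let $G$ be a smooth family of exact two-forms on $M\times[0,T)$ which, for one
choice of sign and some $S$ of finite energy, solves
\begin{equation}\label{G}
\p_tG=d(\dv_\pm G+S).
\end{equation}
Define
$$D(s)=\inf\{\mathcal E_w(s)\,:\ dw=G\ \text{at time}\ t_0-s\}.$$
A fixed primitive at time $0$ shows that $D(t_0)\le C$. If a primitive of $G$ is
evolved by $L_\pm w=S$, it remains a primitive. Indeed, the closed form $Z=dw-G$
solves the linear parabolic system $\p_tZ=d\,\dv_\pm Z-d^*dZ$ with zero initial
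value. So (\ref{energy}) implies
\begin{equation}\label{D}
D(s_2)+c\int_{s_2}^{s_1}\|G\|^2\le(1+\ep)D(s_1)+\frac{Cs_1}{\ep},
\qquad 0<s_2\le s_1\le t_0 .
\end{equation}

\begin{lemma}\label{gain}
If $[s/2,s]$ is $\delta$-good, then, with $C$ independent of $\delta$,
$$D(s/4)\le C\delta^{1/3}D(s)+C\delta^{-2/3}\int_{s/2}^s\|G\|^2+Cs .$$
\end{lemma}

\begin{proof}
Put $I=\int_{s/2}^s\|G\|^2$. Choose $r\in[s/2,s]$ with
$r^2\|E\|_r^2\le C\delta$ and $r\|G\|_r^2\le CI$. Let $w$ be the primitive of $G$
at time $t_0-r$ of least $L^2(\nu_r)$ norm. By Hodge theory it is smooth, and
$d^*w+\<\nabla f,w\>=0$. Lemma \ref{poincare} and (\ref{D}) give
$$\|w\|_{1,r}^2\le CI+C\delta\|w\|_r^2,\qquad \|w\|_r^2\le D(r)\le2D(s)+Cs .$$
By the inequalities of H\"older and Young,
$$\|w\|^2_{3/2,r}\le\|w\|_{1,r}^{2/3}\|w\|_r^{4/3}
\le\delta^{-2/3}\|w\|_{1,r}^2+\delta^{1/3}\|w\|_r^2
\le C\delta^{-2/3}I+C\delta^{1/3}\|w\|^2_r .$$
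Evolve $w$ by $L_\pm w=S$. Since $r\ge2\cdot s/4$, (\ref{pointwise}) and
(\ref{hyper}) give $\|w\|_{s/4}\le\|w\|_{3/2,r}+C\sqrt s$. The lemma follows.
\end{proof}

We shall use an elementary observation twice. Suppose $y_k\ge0$ satisfy
$y_{k+1}\le Cy_k+C$ for all $k$, and $y_{k+1}\le\vartheta y_k+C$ for all but $N$
values of $k$, where $0<\vartheta<1$. Then $y_k$ is bounded in terms of
$y_0,C,\vartheta$ and $N$.

\step{Schwarz Estimate}

We now show that $\lambda=\Lambda\eta$ is bounded. Let $u$ solve $\Box u=\lambda$
with $u(\cdot,0)=0$, and put $\chi=\eta+dd^cu$. Then $u\ge0$,
$\p_tu=\Lambda\chi$, and (\ref{plus}) holds. The main task is to bound $u$ from
above. In this step we take
$$G=\Omega-2\tau\hat\rho-\chi ,$$
which is exact by (\ref{eta}). By (\ref{minus}), $\dv_+\Omega=2H\cdot\Omega$. Thus
$$\p_tG=-2dA+d\,\dv_+(G-\Omega)=d(\dv_+G+S),\qquad S=-2H\cdot\Omega-2A,$$
and $S$ has finite energy by (\ref{c0}).

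Fix $\delta$ so that $C\delta^{1/3}\le\frac12$ in Lemma \ref{gain}. Estimating the
integral in that lemma by (\ref{D}), we find $C_1\ge1$ such that
$$D(s/4)\le\tfrac12D(s)+C_1\big((1+\ep)D(s)-D(s/4)\big)+Cs/\ep$$
whenever $[s/2,s]$ is $\delta$-good. With $\ep=1/(4C_1)$ this becomes
$$D(s/4)\le\frac{C_1+3/4}{C_1+1}\,D(s)+Cs .$$
Choose $\gamma\in(0,1)$ with $4^\gamma(C_1+3/4)<C_1+1$. The observation above
applies to $y_k=D(s_k)/s_k^\gamma$ with $s_k=4^{-k}t_0$, using (\ref{D}) at the
boundedly many scales which are not good. Using (\ref{D}) once more, we obtain
\begin{equation}\label{holder}
D(s)+\int_{s/2}^s\|G\|^2\le Cs^\gamma,\qquad 0<s\le t_0 .
\end{equation}

By (\ref{holder}) and the finite energy of $A$, there are $r\in[\tau_0/2,\tau_0]$
and a primitive $w$ of $G$ at time $t_0-r$ such that
$$\|w\|_r^2\le C\tau_0^\gamma,\qquad \|G\|_r^2\le C\tau_0^{\gamma-1},\qquad
\|A\|_r^2\le C\tau_0^{-1}.$$
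Evolve $w$ by $L_+w=S$, and put $a=w-2\tau A$ and $F=\Omega-2\tau\rho$.
By (\ref{A}),
$$L_+a=S+2A+4\tau H\cdot\rho=-2H\cdot F,\qquad da=F-\chi .$$
By (\ref{plus}),
$\Box(\tau\Lambda\chi)=-\Lambda\chi+\tau\<\rho,\chi\>=-\frac12\<F,\chi\>$.
So (\ref{square}) gives the exact identity
\begin{equation}\label{key}
\Box\big(|a|^2+4\tau\Lambda\chi\big)=-2|\nabla^+a-F|^2\le0 .
\end{equation}
Since $\sigma\ge-C$, we have $\Lambda\chi=n-2\tau\sigma-\Lambda G\le C+C|G|$. Hence
\begin{equation*}
\begin{split}
4\tau_0\,\Lambda\chi(x_0,t_0)&\le\int\big(|a|^2+4\tau\Lambda\chi\big)d\nu_r\\
&\le C\big(\tau_0^\gamma+\tau_0+\tau_0^{(1+\gamma)/2}\big)\le C\tau_0^\gamma .
\end{split}
\end{equation*}
The base point is arbitrary, so $\p_tu\le C\tau^{\gamma-1}$. This is integrable,
and therefore
\begin{equation}\label{u}
0\le u\le C .
\end{equation}

The rest follows the K\"ahler case \cite{song-tian,zhang}. Locally
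$\lambda=|\p\Phi|^2$, where $\p\Phi$ is a holomorphic section of
$T^*M\otimes\Phi^*T\mathbb C^N$. Finitely many charts cover $Y$, so the ambient
metrics may be taken to have bounded curvature. In the Chern-Lu formula the term
$\Ric^{(2)}$ cancels by (\ref{hcf}), and $Q$ has a favorable sign. So for some
$K>0$,
\begin{equation}\label{schwarz}
\Box\log\lambda\le K\lambda\qquad\text{where }\lambda>0 .
\end{equation}
The Maximum Principle for $\log\lambda-Ku$ gives $\lambda\le C$, and so
$|\eta|\le C$. Now (\ref{schwarz}) implies $\Box\lambda\le C-c|\nabla\lambda|^2$.
This also holds at zeros of $\lambda$, which are minima. By (\ref{dual}),
{\it $\nabla\lambda$ has finite energy}.

\step{Linear Decay}

From here on we take
$$G=\Omega-2\tau\rho-\eta,$$
and $D$ refers to this exact form. By (\ref{minus}),
$\p_tG=d\,\dv_-(G+\eta)$. So (\ref{G}) holds with the minus sign and with
$$S=\dv_-\eta=d^c\lambda-2H\cdot\eta ,$$
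which has finite energy. Let $w$ be a primitive of $G$ evolving by $L_-w=S$. Since
$L_+w=L_-w-2H\cdot G$, (\ref{A}) gives
\begin{equation}\label{pair}
L_+w'=d^c\lambda-2H\cdot\Omega-2A,\qquad\text{where}\quad w':=w+2\tau A .
\end{equation}
The terms containing $\rho$ have cancelled, and the right side has finite energy.
So $2\tau A=w'-w$ is the difference of two forms to which Lemma \ref{linear}
applies. We use this to prove
\begin{equation}\label{decay}
D(\tau_0)\le C\tau_0 .
\end{equation}

Let $\tau_0\le s\le t_0$ and suppose that $[s/64,s]$ is $\delta$-good. Here
$\delta$ is to be chosen anew, and $C$ does not depend on it. On this interval
$s/64\le\tau\le2s$. Choose $r\in[s/2,s]$ with $\|A\|_r^2\le C/s$. By (\ref{D}),
there is a primitive $w$ at time $t_0-r$ with $\|w\|_r^2\le2D(s)+Cs$. Evolve it,
and let $v$ solve $\Box v=0$ with initial value $|w|+|w'|$. By (\ref{pointwise})
and (\ref{hyper}),
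$$2\tau|A|\le v+C\sqrt s,\qquad
\|v\|^2_{4,s/8}\le\|v\|_r^2\le C\big(D(s)+s\big).$$
Take $q=v^4$, $P=4v^2|\nabla v|^2$ and $k=0$ in (\ref{weight}). It gives
$\int_0^{s/8}\||H|v^2\|^2\le C\|v\|^4_{4,s/8}$. Since
$\int_{s/64}^{s}\|H\|^2\le\delta$, Cauchy-Schwarz yields
$\int_{s/64}^{s/8}\||H|v\|^2\le C\delta^{1/2}(D(s)+s)$. Consequently
\begin{equation}\label{HA}
s^2\int_{s/64}^{s/8}\big\||H|A\big\|^2\le C\delta^{1/2}D(s)+Cs .
\end{equation}

By (\ref{bochner}), (\ref{A}) and $\nabla^+A=\rho+B$,
$$\Box|A|^2=-2|\rho+B|^2-2\<\iota_AH,\rho\>
\le-\tfrac12|\rho|^2+2|B|^2+2|H|^2|A|^2 .$$
Choose $r'\in[s/16,s/8]$ with $\|A\|^2_{r'}\le C/s$, and apply (\ref{dual}) on
$[s/32,r']$. With (\ref{average}) and (\ref{HA}), we get
$$\int_{s/32}^{s/16}\|G\|^2\le Cs+Cs^2\int_{s/32}^{s/16}\|\rho\|^2
\le C\delta^{1/2}D(s)+Cs .$$
Insert this in Lemma \ref{gain}, applied with $s/16$ and $\delta^{1/2}$ in place
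of $s$ and $\delta$. As $D(s/16)\le2D(s)+Cs$, the result is
$$D(s/64)\le C\delta^{1/6}D(s)+C\delta^{-1/3}s .$$

Fix $\delta$ with $C\delta^{1/6}\le1/128$, and put $y_k=D(s_k)/s_k$ with
$s_k=64^{-k}t_0$. As long as $s_k\ge\tau_0$, we have $y_{k+1}\le\frac12y_k+C$ for
all but boundedly many $k$. By (\ref{D}), we always have $y_{k+1}\le128y_k+C$. So
$D(s_k)\le Cs_k$ for the last $k$ with $s_k\ge\tau_0$, and (\ref{decay}) follows
from (\ref{D}).

\step{Pointwise Estimate}

By (\ref{decay}), (\ref{D}) and the finite energy of $A$, there are
$r\in[\tau_0/2,\tau_0]$ and a primitive $w$ of $G$ at time $t_0-r$ with
$\|w\|_r^2+\|w'\|_r^2\le C\tau_0$. Evolve $w$ up to time $t_0$, and apply
(\ref{energy}) with $s_2=0$ to both $w$ and $w'$. This gives
$$\big(|w|^2+|w'|^2\big)(x_0,t_0)
+\int_0^r\big(\|dw\|^2+\|\nabla^+w\|^2+\|\nabla^+w'\|^2\big)\le C\tau_0 .$$
On this interval $\tau\ge\tau_0$, while $2\tau A=w'-w$ and
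$2\tau\rho=\Omega-\eta-dw$. Therefore
$$|A|^2(x_0,t_0)+\int_0^r\|B\|^2\le\frac C{\tau_0}.$$
Finally, by (\ref{R}) and (\ref{average}),
$$R^{H,\phi}(x_0,t_0)=\int R^{H,\phi}d\nu_r+2\int_0^r\|B\|^2\le\frac{C}{\tau_0}.$$
Since $|A|=|\theta-d\phi|$ and the flow is smooth on $[0,T/2]$, the proof of
Theorem \ref{th:typeI} is complete.

\section{Proof of Theorem \ref{th:geometry}}

We need an extension criterion. By the estimate of J. Jordan and Streets
\cite[Theorem 1.2]{jordan-streets}, see also \cite[Theorem 1.7]{s-born}, the flow
continues past a finite time if $\omega$ stays uniformly equivalent to $\omega_0$
and $\beta$ stays bounded. Here $|\beta|\le C$ by (\ref{c0}), and
$\omega^n\le C\omega_0^n$ by (\ref{c0}), (\ref{volume}) and $\sigma\ge-C$.
So the maximality of $T<\infty$ implies
\begin{equation}\label{singular}
\sup_{M\times[0,T)}\Lambda\kappa=\infty\qquad
\text{for every K\"ahler form }\kappa .
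\end{equation}

\step{Sharpness of the Rate}

This part follows the idea of the blow-up theorem in \cite{zhang}. Let $\kappa$
be a K\"ahler form in $[\Omega_0]$, and write
$\kappa=\eta+2T\hat\rho(0)+dd^ch$. Put $\psi=\int_0^t\sigma\,dt'$. By
(\ref{volume}), $\Box\psi=\Lambda(\hat\rho(0))$, so
$\Box(u+2T\psi-h)=\Lambda\kappa$. Inequality (\ref{schwarz}) holds for
$\Lambda\kappa$ too, with some $K>0$. The Maximum Principle and (\ref{u}) give
$$\log\Lambda\kappa\le C+2KT\psi .$$
If (1) fails, then (\ref{sigma}) gives $2KT\psi\le C-\frac12\log\tau$, and so
$\Lambda\kappa\le C\tau^{-1/2}$. Then $\Box\log\Lambda\kappa\le C\tau^{-1/2}$,
which is integrable in time. Hence $\Lambda\kappa\le C$, contradicting
(\ref{singular}).

\step{Volume of Balls}

We use Perelman's argument \cite{perelman}. It suffices to consider a time
$t_0\ge T/2$ and $r^2\le T-t_0$. By (\ref{c0}) we may replace the volume by
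$d\mu=e^{-\phi}dV$. Let $z>0$ be smooth with $\int z^2d\mu=1$, and solve the
conjugate heat equation backwards from $z^2d\mu$ at time $t_0$. Inequality
(\ref{W}) holds for this solution with $s=r^2+t_0-t$. The total contribution of
$\frac16\|H\|^2$ is at most $\sup\phi$, by (\ref{dilaton}). At time $0$ we have
$s\in[T/2,T]$. Hence $\mathcal W\ge-C$ at time $t_0$. At that time
$$\mathcal F=\int\big(R^{H,\phi}z^2+4|\nabla z|^2\big)d\mu,\qquad
f=\phi-\log z^2-n\log(4\pi r^2),$$
and $r^2R^{H,\phi}\le C$ by Theorem \ref{th:typeI}. Thus
$$\int z^2\log z^2\,d\mu\le4r^2\int|\nabla z|^2d\mu-2n\log r+C .$$
By approximation this holds for Lipschitz $z\ge0$. Write $V(r)=\mu(B(x,r))$, and
take for $z$ a multiple of the usual cutoff which is supported in $B(x,r)$ and
equals $1$ on $B(x,r/2)$. Jensen's inequality gives
$$\log\frac{V(r)}{r^{2n}}\ge-C-C\,\frac{V(r)}{V(r/2)} .$$
Let $j\ge0$ be the first integer with $V(2^{-j}r)\le2^{2n+1}V(2^{-j-1}r)$. It
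exists because the metric is smooth. The last inequality at radius $2^{-j}r$ gives
$V(2^{-j}r)\ge c(2^{-j}r)^{2n}$. So $V(r)\ge2^{(2n+1)j}V(2^{-j}r)\ge cr^{2n}$,
which is (2).

\step{The Fano Case}

Here $[\Omega_t]=2\pi(1-2t)c_1(M)$. This class is K\"ahler as long as the flow
exists, so $T\le\frac12$. If $T<\frac12$, we can take $Y=M$ and a K\"ahler form
$\eta$ in (\ref{eta}). The bound $\Lambda\eta\le C$ then contradicts
(\ref{singular}). So $T=\frac12$, and
$$\int_M\omega^n\le\int_M\Omega^n\le C(T-t)^n .$$
By (2), $M$ contains at most $C$ disjoint balls of radius $\sqrt{T-t}$. Placing
such balls along a minimizing geodesic gives the diameter bound. This completes
the proof of Theorem \ref{th:geometry}.

\section{Further Remarks}

\begin{itemize}

\item In the Fano case, the metrics $\omega(t)/(1-2t)$ form the normalized
pluriclosed flow, up to a change of time. Our theorems say that its generalized
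scalar curvature and diameter are uniformly bounded, and that its volume ratios
at scales up to $1$ are bounded from below. These are the counterparts of
Perelman's estimates \cite{sesum-tian}, for every pluriclosed metric in the class.

\item We do not obtain separate pointwise bounds for $R$, for $|H|^2$, or for the
Bismut scalar curvature $\Lambda\rho$. The last of these is of Type I after
integration in time. Indeed $\Lambda\rho=\sigma-\p_t\phi$ gives, at every point,
$$-C\le\int_{t_1}^{t_2}\Lambda\rho\,dt\le C+C\log\frac{T-t_1}{T-t_2},
\qquad 0\le t_1\le t_2<T .$$
In particular $c(T-t)^C\omega_0^n\le\omega^n\le C\omega_0^n$.

\item If $\omega_0$ is K\"ahler, then $A=0$ and $B=-\rho$, and (\ref{decay})
follows directly from (\ref{average}), (\ref{D}) and Lemma \ref{gain}. This gives
a proof of the theorem of Jian and Song which takes no limits of flows. Like
theirs, it relies on \cite{hx} for the form $\eta$. That result is not needed when
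$[\Omega_T]$ is already known to be semi-ample, as in the Fano case.

\item For the K\"ahler-Ricci flow, Jian and Song \cite{js2} go on to prove a
uniform diameter bound and a Type I bound for the diameters of the fibres of
$\Phi$. Theorem \ref{th:geometry} extends this to the pluriclosed flow only when
$Y$ is a point. We do not address the general case.

\end{itemize}

\begin{thebibliography}{99}
\bibitem{perelman} Perelman, Grisha: The entropy formula for the Ricci flow and
its geometric applications. ArXiv:math/0211159.
\end{thebibliography}

\end{document}
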